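\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{ppsn}[thm]{Proposition}
\newtheorem{crlre}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmrk}[thm]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\hil}{\mathcal{H}}
\newcommand{\MIN}{\operatorname{MIN}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Banach Spaces with a Unique Operator Space Structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the complex Banach spaces on which all isometric embeddings into $\mathcal B(\hil)$ induce the same matrix norms. In dimension at least two, they are $\ell_\infty^2$ and the spaces $\C^2$ with norm $\max_{|t|\le\theta}|z+e^{it}w|$, where $0<\theta\le\pi$. This settles a problem of Paulsen: the two known examples $\ell_\infty^2$ and $\ell_1^2$ are the endpoints of a continuum, and there are no further examples. None of the new spaces embeds isometrically into a Schatten class $S_p$, $1\le p\le\infty$. We also obtain a converse to And\^o's theorem: the disc and the bidisc are the only unit balls of norms on $\C^d$ for which being a spectral set implies being a complete spectral set. For $d\ge3$, this implication fails for every compact set with non-empty interior.
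\end{abstract}
\maketitle

\section{Introduction and main results}

Every complex Banach space $X$ embeds isometrically into $\mathcal B(\hil)$ for some Hilbert space $\hil$. Such an embedding also puts a norm on each matrix space $M_m(X)$, and this sequence of norms is called an \textit{operator space structure} on $X$. Different embeddings usually give different structures, as the row and column embeddings of $\ell_2^2$ show. Paulsen \cite{Pa92} studied the spaces for which the structure is unique, because of their role in the dilation problems raised by the work of And\^o \cite{An63} and Parrott \cite{Par70}. He showed that $\ell_1^2$ and $\ell_\infty^2$ have a unique structure and that no space of dimension at least five does. An argument of Ricard excludes dimensions three and four \cite[Exercise 3.7]{Pi03}. This left Paulsen's question whether $\ell_1^2$ and $\ell_\infty^2$ are the only two-dimensional examples. A necessary condition is Property P of Bagchi and Misra \cite{BaMi95}, or equivalently the $2$-summing property of Arias, Figiel, Johnson and Schechtman \cite{AFJS95}.

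This question is one of the origins of the recent work on isometric embeddings into Schatten classes. Misra, Pal and Varughese \cite{MPV19} studied it for norms of the form $\|zA+wB\|$, with $A$ and $B$ matrices, which made it important to know which norms have this form. Gupta and Reza \cite{GuRe18} proved that the norm of $\ell_1^2$ does not. Ray \cite{Ra20} extended their result to compact operators and found further planes with more than one operator space structure. Chattopadhyay, Hong, Pal, Pradhan and Ray \cite{CHPPR} then ruled out isometric embeddings of $S_q^m$ into $S_p^n$ for most pairs of exponents. See \cite{CPS26,XZL26} for later work on that problem.

In this paper we answer Paulsen's question by a complete classification. For $0<\theta\le\pi$, let $X_\theta$ be $\C^2$ with the norm
\[
\|(z,w)\|_\theta=\max_{|t|\le\theta}|z+e^{it}w|.
\]
Thus $X_\pi=\ell_1^2$. We put $X_0=\ell_\infty^2$.

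\begin{thm}\label{main}
A complex Banach space of dimension at least two has a unique operator space structure if and only if it is isometric to $X_\theta$ for some $\theta\in[0,\pi]$. These spaces are pairwise non-isometric, and $X_\theta^*$ is isometric to $X_{\pi-\theta}$.
\end{thm}

The new examples cannot be found among spaces of matrices or compact operators.

\begin{crlre}\label{schatten}
Let $1\le p\le\infty$, and let $X$ be a closed subspace of $S_p$ of dimension at least two. Then $X$ has a unique operator space structure if and only if either $p=1$ and $X$ is isometric to $\ell_1^2$, or $p=\infty$ and $X$ is isometric to $\ell_\infty^2$.
\end{crlre}

We next return to dilation theory. Let $K\subset\C^d$ be compact, and let $\mathcal R(K)$ be the algebra of quotients $f/g$ of polynomials such that $g$ has no zero on $K$. Let $T$ be a commuting $d$-tuple of Hilbert space operators with joint spectrum in $K$. Then $K$ is a \textit{spectral set} for $T$ if $\|f(T)\|\le\sup_K|f|$ for all $f\in\mathcal R(K)$. It is a \textit{complete spectral set} if the same holds for matrices over $\mathcal R(K)$. By Arveson's theorem \cite{Ar72}, the second condition means that $T$ has a normal rational dilation with spectrum in $\partial K$. We say that $K$ has the \textit{dilation property} if the first condition always implies the second. The closed disc and the closed bidisc have this property, by the theorems of Sz.-Nagy and And\^o.

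\begin{thm}\label{dilation}
Let $K\subset\C^d$ be a compact set with non-empty interior.
\begin{enumerate}[(i)]
\item If $d\ge3$, then $K$ fails the dilation property, already for a tuple of $6\times6$ matrices.
\item If $d=2$ and $K$ is the unit ball of a norm, then $K$ has the dilation property if and only if it is a linear image of the closed bidisc.
\item If $d=2$ and $K$ is the closure of a domain with $C^2$ boundary, then $K$ fails the dilation property.
\end{enumerate}
\end{thm}

For unit balls of norms, (i) follows from the results of Paulsen and Ricard quoted above. The general statement applies, for example, to the symmetrized polydiscs of dimension at least three and to the tetrablock. For the tetrablock, the problem was studied in \cite{Pal15} and left unresolved in \cite{BaSa20}. Some hypothesis on $K$ is needed when $d=2$, since the symmetrized bidisc has the dilation property \cite{AgYo00}.

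The proofs have three main ingredients.
\begin{itemize}
\item[(i)] \textit{Constrained dilations:} The Fej\'er--Riesz theorem dilates a contraction on $X_\theta$ to a pair of isometries $V,W$ such that the numerical range of $V^*W$ lies in a half-plane. A theorem of Choi and Li \cite{ChLi01} then replaces $V^*W$ by a unitary with spectrum in the required arc.
\item[(ii)] \textit{A two-point test:} We couple two ellipsoids circumscribed about the unit ball into a single matrix-valued contraction. If the operator space structure is unique, the two contact points must have two common norming functionals. This condition for $X$ and for $X^*$ determines the unit ball.
\item[(iii)] \textit{Point derivations:} Following Parrott, Misra and Paulsen \cite{Par70,Mi94,Pa92}, we test the dilation property on tuples which see only the first derivative at one point. For $d\ge3$ we use the exterior algebra estimate behind the argument of Paulsen and Ricard, and lift contact points to functions so that no convexity is needed. For the balls of $X_\theta$, $\theta>0$, the origin gives no obstruction and we use a point near the boundary.
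\end{itemize}

Section \ref{prel} collects the results we quote. Section \ref{exist} treats the spaces $X_\theta$, and Section \ref{rigid} completes the proof of Theorem \ref{main}. Corollary \ref{schatten} is proved in Section \ref{embed} and Theorem \ref{dilation} in Section \ref{spectral}.

\section{Preliminaries}\label{prel}

We write $\T$ for the unit circle, $|\cdot|$ for the Euclidean norm and $(e_i)$ for the standard basis. The Schatten classes on $\ell_2$ are denoted by $S_p$, and $S_\infty$ is the space of compact operators. For a linear map $u$, we put $u_m=\mathrm{id}_{M_m}\otimes u$.

\subsection{The minimal operator space structure:}
The following facts can be found in \cite[Chapter 3]{Pi03}. If $X$ is isometrically a subspace of $C(S)$, with $S$ compact, then the norms $\sup_{s\in S}\|F(s)\|$ on $M_m(X)$ depend only on the norm of $X$. They form the smallest operator space structure on $X$, denoted by $\MIN(X)$. The structure on $X$ is unique if and only if every contraction $u:X\to M_n$, for every $n$, is completely contractive on $\MIN(X)$. The same then holds for contractions with values in rectangular matrices.

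Suppose that $X$ has a finite basis $(x_i)$, with dual basis $(\phi_i)$. The unit ball of $M_m(\MIN(X))$ consists of the tensors $\sum_i v(\phi_i)\otimes x_i$ with $v:X^*\to M_m$ contractive. Hence uniqueness means that
\[
\Big\|\sum_i v(\phi_i)\otimes u(x_i)\Big\|\le1
\]
for all matrix-valued contractions $u$ on $X$ and $v$ on $X^*$. In particular, $X$ has a unique structure if and only if $X^*$ does.

\subsection{Factorization and dilation theorems:}
The first theorem combines Wittstock's extension theorem with the factorization theorem for completely bounded maps.

\begin{thm}[{\cite[Chapter 8]{Pa02}}]\label{witt}
Let $Z\subset C(S)$ be a subspace and let $u:Z\to\mathcal B(\hil_1,\hil_2)$ be completely contractive. There are a unital $*$-representation $\rho$ of $C(S)$ on a Hilbert space $\hil$ and contractions $V:\hil_1\to\hil$, $W:\hil_2\to\hil$ such that $u(f)=W^*\rho(f)V$ for all $f\in Z$.
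\end{thm}

The second is the matrix Fej\'er--Riesz theorem on the line.

\begin{thm}[{\cite[Chapter 6]{RoRo85}}]\label{fejer}
Let $P$ be a polynomial of degree at most $2k$ with coefficients in $M_n$, such that $P(\tau)\ge0$ for all $\tau\in\R$. Then $P(\tau)=Q(\tau)^*Q(\tau)$ on $\R$, for a polynomial $Q$ of degree at most $k$ with coefficients in $M_n$.
\end{thm}

The third is due to Choi and Li. We have changed the sign in their statement.

\begin{thm}[{\cite{ChLi01}}]\label{choili}
Let $D$ be a contraction on $\hil$ with $D+D^*\ge\mu I$, where $\mu\in\R$. There is a unitary $U$ on $\hil\oplus\hil$ such that $U+U^*\ge\mu I$ and $D=J^*UJ$, where $J$ is the inclusion of the first summand.
\end{thm}

\subsection{Reduction to point derivations:}
Let $y$ be an interior point of a compact set $K\subset\C^d$. We put
\[
Z_y=\{f\in\mathcal R(K):f(y)=0\}\subset C(K).
\]
The next lemma is well known (see \cite{Mi94,Pa92}).

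\begin{lma}\label{parrott}
Let $N_1,\dots,N_d$ be $m\times n$ matrices, and suppose that $u(f)=\sum_i\partial_if(y)N_i$ is contractive on $Z_y$. Then $K$ is a spectral set for the commuting matrices
\[
T_i=\begin{bmatrix}y_iI_m&N_i\\0&y_iI_n\end{bmatrix},\qquad 1\le i\le d.
\]
If $K$ is a complete spectral set for $T$, then $u$ is completely contractive on $Z_y$.
\end{lma}

\begin{proof}
Since $(T_i-y_i)(T_j-y_j)=0$, we have
\[
f(T)=\begin{bmatrix}0&u(f)\\0&0\end{bmatrix},\qquad f\in Z_y.
\]
This gives the last assertion. Now let $f\in\mathcal R(K)$ satisfy $\sup_K|f|<1$. The function $g=(f-f(y))/(1-\overline{f(y)}f)$ lies in the unit ball of $Z_y$, so $\|g(T)\|\le1$. As $f$ is the composition of $g$ with an automorphism of the disc, von Neumann's inequality gives $\|f(T)\|\le1$.
\end{proof}

\section{Uniqueness for the spaces $X_\theta$:}\label{exist}

For $0<\theta\le\pi$ and $s,r\ge0$, the definition of the norm gives
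\begin{equation}\label{realnorm}
\|(s,-r)\|_\theta=|s-re^{i\theta}|.
\end{equation}
These vectors turn out to be enough to test complete contractivity.

\begin{ppsn}\label{ineq}
Let $0<\theta\le\pi$, and let $A,B\in M_n$ satisfy $\|sA-rB\|\le|s-re^{i\theta}|$ for all $s,r\ge0$. Then, for all $m$ and all $C_1,C_2\in M_m$,
\[
\|C_1\otimes A+C_2\otimes B\|\le\max_{|t|\le\theta}\|C_1+e^{it}C_2\|.
\]
\end{ppsn}

\begin{proof}
By hypothesis,
\[
P(\tau)=(1-2\tau^2\cos\theta+\tau^4)I-(A-\tau^2B)^*(A-\tau^2B)
\]
is positive semidefinite for real $\tau$. By Theorem \ref{fejer}, we can write $P(\tau)=Q(\tau)^*Q(\tau)$ with $Q(\tau)=Q_0+\tau Q_1+\tau^2Q_2$. Comparing the coefficients of $1$, $\tau^4$ and $\tau^2$, we get
\begin{gather*}
A^*A+Q_0^*Q_0=I,\qquad B^*B+Q_2^*Q_2=I,\\
A^*B+B^*A-Q_0^*Q_2-Q_2^*Q_0=2\cos\theta\,I+Q_1^*Q_1.
\end{gather*}
Therefore
\[
V=\begin{bmatrix}A\\Q_0\end{bmatrix},\qquad W=\begin{bmatrix}B\\-Q_2\end{bmatrix}
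\]
are isometries, and the contraction $D=V^*W$ satisfies $D+D^*\ge2\cos\theta\,I$. By Theorem \ref{choili}, $D=J^*UJ$ for an isometry $J$ and a unitary $U$ with spectrum in $\{e^{it}:|t|\le\theta\}$.

Put $R=C_1\otimes V+C_2\otimes W$ and $R'=C_1\otimes J+C_2\otimes UJ$. Then
\[
R^*R=(C_1^*C_1+C_2^*C_2)\otimes I+C_1^*C_2\otimes D+C_2^*C_1\otimes D^*=R'^*R'.
\]
Since $C_1\otimes A+C_2\otimes B$ is a block of $R$, we obtain
\[
\|C_1\otimes A+C_2\otimes B\|\le\|R\|=\|R'\|\le\|C_1\otimes I+C_2\otimes U\|.
\]
The spectral theorem for $U$ finishes the proof.
\end{proof}

\begin{thm}\label{family}
For every $\theta\in[0,\pi]$, the space $X_\theta$ has a unique operator space structure and $X_\theta^*$ is isometric to $X_{\pi-\theta}$. The spaces $X_\theta$ are pairwise non-isometric.
\end{thm}

\begin{proof}
Let $\theta>0$, and let $u(z,w)=zA+wB$ be a contraction from $X_\theta$ to $M_n$. By \eqref{realnorm}, Proposition \ref{ineq} applies. The maximum appearing there is the norm of $C_1\otimes e_1+C_2\otimes e_2$ in $M_m(\MIN(X_\theta))$, so $u$ is completely contractive. Uniqueness for $X_0=X_\pi^*$ follows by duality.

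To compute the dual, we may assume $0<\theta<\pi$. The case $m=n=1$ of Proposition \ref{ineq} shows that
\[
\|\xi\|=\max\Big\{\frac{|\xi(s,-r)|}{|s-re^{i\theta}|}:s,r\ge0,\ s+r=1\Big\},\qquad\xi\in X_\theta^*.
\]
Write $\xi(z,w)=\alpha(z+e^{i\theta}w)+\beta(z+e^{-i\theta}w)$. The quotient above equals $|\alpha+e^{2i\varphi}\beta|$, where $\varphi=\arg(s-re^{-i\theta})$ runs through $[0,\pi-\theta]$. Hence $\|\xi\|=\|(\alpha,e^{i(\pi-\theta)}\beta)\|_{\pi-\theta}$.

Finally, let $\theta>0$. The unit ball of $X_\theta^*$ is the convex hull of the functionals $\lambda(1,e^{it})$ with $\lambda\in\T$ and $|t|\le\theta$. All of them are extreme, because they are extreme in the closed bidisc. The vectors on which all these functionals have modulus one are exactly the unimodular multiples of $e_1$ and $e_2$. An isometry from $X_\theta$ onto $X_{\theta'}$, with $\theta'>0$, therefore permutes $e_1,e_2$ up to unimodular factors. Its adjoint carries one arc onto the other by a rotation or a reflection, and so $\theta=\theta'$. The dual ball of $X_0$ has only two extreme points up to unimodular factors, which distinguishes $X_0$ from the others.
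\end{proof}

\section{Non-uniqueness for all other spaces:}\label{rigid}

\subsection{Dimension at least three:}
The following lemma gives the known part of Theorem \ref{main}. We state it for a map factoring through a prescribed quotient, as this is the form needed in Section \ref{spectral}.

\begin{lma}\label{three}
Let $Z\subset C(S)$ be a subspace and let $q:Z\to\C^3$ be a bounded linear surjection. There is a linear map $v:\C^3\to M_3$ such that $u=v\circ q$ satisfies $\|u\|\le1$ and $\|u_3\|\ge2/\sqrt3$.
\end{lma}

\begin{proof}
Let $\mathcal C$ be the closure of the image under $q$ of the unit ball of $Z$. This convex body is invariant under unimodular scalars, and so is the ellipsoid of minimal volume containing it. After composing $q$ with a complex linear isomorphism, we may assume that this ellipsoid is the Euclidean unit ball. John's theorem \cite{Jo48} in $\R^6$ gives finitely many $x_j\in\mathcal C$ and $\lambda_j>0$ with $\sum_j\lambda_j=1$ and $\sum_j\lambda_j(\re\la h,x_j\ra)^2=|h|^2/6$. Adding this identity for $h$ and $ih$, we get
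\begin{equation}\label{john}
\sum_j\lambda_j|\la h,x_j\ra|^2=\tfrac13|h|^2,\qquad h\in\C^3.
\end{equation}

Let $c(x)\in M_3$ be the matrix of $h\mapsto x\times h$, where the cross product is complex bilinear. Lagrange's identity gives $\|c(x)\|=|x|$. Thus $u=c\circ q$ is contractive. For $f_j$ in the unit ball of $Z$, put $F=\sum_j\lambda_jc(\overline{x_j})\otimes f_j$. By \eqref{john} and the Cauchy--Schwarz inequality,
\[
\|F(s)\|=\Big|\sum_j\lambda_j\overline{f_j(s)}\,x_j\Big|\le\sup_{|h|=1}\sum_j\lambda_j|\la h,x_j\ra|\le\frac1{\sqrt3},\qquad s\in S.
\]
Choose the $f_j$ so that $q(f_j)$ tends to $x_j$. By \eqref{john}, $u_3(F)$ then tends to
\[
\sum_j\lambda_jc(\overline{x_j})\otimes c(x_j)=\frac13\sum_{i=1}^3c(e_i)\otimes c(e_i).
\]
This matrix has the eigenvector $\sum_ke_k\otimes e_k$, with eigenvalue $2/3$. Hence $\|u_3\|\ge2/\sqrt3$.
\end{proof}

\subsection{Dimension two:}
In this subsection $X$ is two-dimensional. We identify unit vectors of $X$, or of $X^*$, which differ by a unimodular factor. Thus \textit{distinct} unit vectors are linearly independent.

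\begin{dfn}
Unit vectors $x\in X$ and $\xi\in X^*$ are \textit{incident} if $|\xi(x)|=1$. We denote by $\Lambda(X)$ the set of unit vectors $x\in X$ for which there is a positive definite Hermitian quadratic form $G$ on $X$ with $G\le\|\cdot\|^2$ and $G(x)=1$.
\end{dfn}

In other words, $\Lambda(X)$ is the set of points at which the unit ball touches a circumscribed complex ellipsoid.

\begin{lma}\label{contact}
\begin{enumerate}[(i)]
\item $\|\xi\|=\sup_{x\in\Lambda(X)}|\xi(x)|$ for every $\xi\in X^*$.
\item A unit vector incident with two distinct unit functionals belongs to $\Lambda(X)$.
\item If $x_1,x_2$ are distinct unit vectors and $ax_1+bx_2\in\Lambda(X)$ with $ab\ne0$, then $|a|+|b|>1$.
\end{enumerate}
\end{lma}

\begin{proof}
For (i), fix a positive definite form $G_0$ and maximize $|\xi|^2+\delta G_0$ on the unit sphere. The maximum is attained at a point $x_\delta\in\Lambda(X)$, and $|\xi(x_\delta)|\to\|\xi\|$ as $\delta\downarrow0$. For (ii), take $G=(|\xi|^2+|\eta|^2)/2$, where $\xi,\eta$ are the two functionals. Part (iii) is the strict triangle inequality for the Hilbert norm $G^{1/2}$.
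\end{proof}

The next lemma is the two-point test. Apart from self-duality, it is the only consequence of uniqueness that we shall use.

\begin{lma}\label{test}
Suppose that $X$ has a unique operator space structure. For any two distinct points $x_1,x_2\in\Lambda(X)$, there are two distinct unit functionals each of which is incident with both $x_1$ and $x_2$.
\end{lma}

\begin{proof}
Let $G_1,G_2$ be forms associated with $x_1,x_2$, and let $\phi_1,\phi_2$ be the basis dual to $x_1,x_2$. For small $\epsilon>0$, the formula
\[
\Gamma(x,x')=G_1(x)+G_2(x')-\epsilon|\phi_2(x)|^2-\epsilon|\phi_1(x')|^2+2\epsilon\re\big(\phi_1(x)\overline{\phi_2(x')}\big)
\]
defines a positive definite Hermitian quadratic form on $X\oplus X$. Let $\mathcal K$ be the resulting Hilbert space, and define
\[
u:X\to\mathcal B(\C^2,\mathcal K),\qquad u(x)(s,t)=(sx,tx).
\]
Since $2|s\phi_1(x)|\,|t\phi_2(x)|\le|s\phi_2(x)|^2+|t\phi_1(x)|^2$, we have
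\[
\Gamma(sx,tx)\le|s|^2G_1(x)+|t|^2G_2(x)\le(|s|^2+|t|^2)\|x\|^2.
\]
So $u$ is contractive. Moreover, $u(x_1)e_1=(x_1,0)$ and $u(x_2)e_2=(0,x_2)$ are unit vectors of $\mathcal K$, and their inner product is $\epsilon$.

Let $S$ be the unit sphere of $X^*$, without identifications, and regard $X$ as a subspace of $C(S)$. By uniqueness and Theorem \ref{witt}, $u(x)=W^*\rho(x)V$ with contractions $V$ and $W$. Put $h_j=Ve_j$ and $k_j=\rho(x_j)h_j$. Then
\[
1=\|W^*k_j\|\le\|k_j\|\le\|h_j\|\le1,
\]
so equality holds throughout. A contraction $R$ which preserves the norm of a vector $h$ satisfies $R^*Rh=h$. Applying this to $V$ and to $W^*$, we get
\[
\la h_1,h_2\ra=\la e_1,e_2\ra=0,\qquad\la k_1,k_2\ra=\la W^*k_1,W^*k_2\ra=\epsilon.
\]
Let $E$ be the spectral measure of $\rho$, and let $\mathcal N_j=\{\xi\in S:|\xi(x_j)|=1\}$. The equality $\|k_j\|=\|h_j\|$ gives $E(\mathcal N_j)h_j=h_j$. Hence the complex measure $\mu=\la E(\cdot)h_1,h_2\ra$ is carried by $\mathcal N_1\cap\mathcal N_2$, and
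\[
\int d\mu=0,\qquad\int\xi(x_1)\overline{\xi(x_2)}\,d\mu(\xi)=\epsilon\ne0.
\]
It follows that $\xi(x_1)\overline{\xi(x_2)}$ takes at least two values on $\mathcal N_1\cap\mathcal N_2$. This quantity does not change when $\xi$ is multiplied by a unimodular scalar, so the lemma follows.
\end{proof}

\begin{lma}\label{torus}
Suppose that $X$ has a unique operator space structure. Then, for $Y=X$ or for $Y=X^*$, there are two distinct unit functionals on $Y$ which are incident with every point of $\Lambda(Y)$.
\end{lma}

\begin{proof}
By Lemma \ref{contact}(i), $\Lambda(X)$ contains two distinct points $x_1,x_2$. We write a functional $\xi$ as the pair $(\xi(x_1),\xi(x_2))$. By Lemma \ref{test}, there are $\omega_1\ne\omega_2$ in $\T$ such that $\xi_1=(1,\omega_1)$ and $\xi_2=(1,\omega_2)$ have norm one. Let $I_1,I_2$ be the two open arcs of $\T\setminus\{\omega_1,\omega_2\}$, and let $D_k=\conv\overline{I_k}$. The closed unit disc is $D_1\cup D_2$.

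Let $x=ax_1+bx_2\in\Lambda(X)$ be distinct from $x_1$ and $x_2$, so that $ab\ne0$. The function $\omega\mapsto|a+\omega b|$ has a unique maximum point on $\T$, and it decreases strictly with the angular distance from that point. Its maximum exceeds $1$ by Lemma \ref{contact}(iii), whereas its values at $\omega_1,\omega_2$ are at most $1$. We say that $x$ has \textit{type} $k$ if the maximum point lies in $I_k$.

Suppose that $x$ has type $k$, and let $l\ne k$. Then $|a+\omega b|<1$ for all $\omega\in I_l$. We claim that
\begin{equation}\label{lune}
|a+\zeta b|<1\quad\text{and}\quad|\bar\zeta a+b|<1\qquad\text{for all }\zeta\in D_l\setminus\{\omega_1,\omega_2\}.
\end{equation}
Indeed, $\{\zeta:|a+\zeta b|\le1\}$ is a closed disc which contains $\overline{I_l}$, and hence $D_l$. A point of $D_l$ on its boundary is an extreme point of $D_l$. It therefore lies in $\overline{I_l}$, and must be $\omega_1$ or $\omega_2$. The second inequality is proved in the same way, since the two expressions agree on $\T$.

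\smallskip
\noindent\textbf{Case-1:} Both types occur. Each unit functional has coordinates of modulus at most one. It can thus be written as $\lambda(1,\zeta)$ or $\lambda(\bar\zeta,1)$, with $|\lambda|\le1$ and $\zeta\in D_1\cup D_2$. By \eqref{lune}, a functional incident with points of both types has $\zeta\in\{\omega_1,\omega_2\}$, and so it is $\xi_1$ or $\xi_2$. Now let $x\in\Lambda(X)$ be distinct from $x_1,x_2$, and apply Lemma \ref{test} to $x$ and a point of the other type. The two functionals it provides must be $\xi_1$ and $\xi_2$. The conclusion holds with $Y=X$.

\smallskip
\noindent\textbf{Case-2:} For some $l$, no point has type $l$. Choose $\omega\in I_l$ and put $\xi=(1,\omega)$. Then $|\xi(x)|<1$ for all $x\in\Lambda(X)$ other than $x_1,x_2$. By Lemma \ref{contact}(i), $\|\xi\|=1$, and by Lemma \ref{contact}(ii) applied to $X^*$, $\xi\in\Lambda(X^*)$. Let $\eta$ be any other point of $\Lambda(X^*)$. Lemma \ref{test}, applied to $X^*$, gives two distinct unit vectors of $X$ incident with both $\xi$ and $\eta$. They belong to $\Lambda(X)$ by Lemma \ref{contact}(ii), so they are $x_1$ and $x_2$. The conclusion holds with $Y=X^*$.
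\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
In view of Theorem \ref{family}, we only have to show that a space $X$ with a unique structure and $\dim X\ge2$ belongs to the family. If $\dim X\ge3$, then $X$ admits a bounded surjection onto $\C^3$, and Lemma \ref{three} contradicts uniqueness. Hence $\dim X=2$.

Both uniqueness and the family are invariant under duality, so we may assume that Lemma \ref{torus} holds with $Y=X$. Use its two functionals as coordinates on $X$. By Lemma \ref{contact}(ii),
\[
\Lambda(X)=\{(1,\omega):\omega\in\Sigma\},\qquad\text{where }\Sigma=\{\omega\in\T:\|(1,\omega)\|=1\}.
\]
The set $\Sigma$ is closed. By Lemma \ref{contact}(i), it has at least two points, and
\begin{equation}\label{dualnorm}
\|(\alpha,\beta)\|_{X^*}=\max_{\omega\in\Sigma}|\alpha+\omega\beta|.
\end{equation}
If $\T\setminus\Sigma$ has at most one component, then $\Sigma$ is $\T$ or a non-degenerate closed arc. Thus $X^*$ is isometric to $X_\theta$ for some $0<\theta\le\pi$.

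Suppose instead that $\T\setminus\Sigma$ has two different components $I$ and $I'$. Let $\omega_I$ be the midpoint of $I$, and let $\eta_I$ be the normalization of the functional $(1,\overline{\omega_I})$. The maximum of $|1+\overline{\omega_I}\,\omega|$ on $\Sigma$ is attained exactly at the two endpoints of $I$. So $\eta_I$ is incident with exactly two points of $\Lambda(X)$, and $\eta_I\in\Lambda(X^*)$ by Lemma \ref{contact}(ii). Define $\eta_{I'}$ in the same way. It is distinct from $\eta_I$. By Lemmas \ref{test} and \ref{contact}(ii), two points of $\Lambda(X)$ are incident with both functionals. Hence $I$ and $I'$ have the same endpoints, and $\Sigma$ consists of these two points. By \eqref{dualnorm}, $X^*$ is isometric to $X_0$.

In both cases $X$ belongs to the family, by the duality in Theorem \ref{family}.
\end{proof}

\section{Embeddability of $X_\theta$ into $S_p$:}\label{embed}

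Corollary \ref{schatten} follows from Theorem \ref{main} and the next result. The case $\theta=\pi$, $p=\infty$ is due to Ray \cite{Ra20}.

\begin{thm}
Let $0\le\theta\le\pi$ and $1\le p\le\infty$. Then $X_\theta$ embeds isometrically into $S_p$ if and only if $(\theta,p)=(\pi,1)$ or $(\theta,p)=(0,\infty)$.
\end{thm}

\begin{proof}
Diagonal matrices give the two embeddings. We exclude the others.

\smallskip
\noindent\textbf{Case-1:} Let $1<p<\infty$. The space $S_p$ is strictly convex. The space $X_0$ is not, and neither is $X_\theta$ for $\theta>0$, since $\|e_1\|_\theta=\|e_2\|_\theta=1$ and $\|e_1+e_2\|_\theta=2$.

\smallskip
\noindent\textbf{Case-2:} Let $p=1$ and $\theta<\pi$. On a non-empty open set, the norm of $X_\theta$ is the modulus of a linear functional. This is clear for $\theta=0$. For $\theta>0$, it equals $|z+e^{i\theta}w|$ whenever $zw\ne0$ and $\arg(z\bar w)\in(\theta,\pi)$. Hence there are $x$ and $x'\ne0$ with $\|x+e^{it}x'\|=\|x\|$ for all $t$. As in \cite{CHPPR}, we now use Haagerup's PL-convexity inequality \cite[Theorem 4.3]{DGT84}: there is $c>0$ such that
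\[
\|x\|^2+c\|x'\|^2\le\frac1{2\pi}\int_0^{2\pi}\|x+e^{it}x'\|^2\,dt,\qquad x,x'\in S_1.
\]
It shows that $S_1$ contains no such pair.

\smallskip
\noindent\textbf{Case-3:} Let $p=\infty$ and $\theta>0$, and suppose that $(z,w)\mapsto zA+wB$ is an isometry into $S_\infty$. Then $\|A\|=\|B\|=1$, and $\|A+e^{-it}B\|=2$ for $|t|\le\theta$. By compactness, the last norm is attained at a unit vector $h$. This forces $Bh=e^{it}Ah$ and $\|Ah\|=1$, whence $A^*Bh=e^{it}h$. The compact operator $A^*B$ would have uncountably many eigenvalues, which is impossible.
\end{proof}

\section{Spectral sets and complete spectral sets:}\label{spectral}

The dilation property is invariant under complex affine changes of coordinates. The following lemma provides the obstruction near the boundary. We denote the coordinates of $\C^2$ by $(a,b)$.

\begin{lma}\label{boundary}
Let $K\subset\C^2$ be a compact set containing the closed Euclidean unit ball. Suppose that, for some $\kappa\in\R$ and $0<\epsilon<1$,
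\[
\re(1-a-\kappa b^2)\ge\epsilon|b|^2,\qquad(a,b)\in K.
\]
Then $K$ fails the dilation property.
\end{lma}

\begin{proof}
Put $r=1-\epsilon$, $y=(r,0)$ and $\sigma=1-r^2=\epsilon(2-\epsilon)$. The map
\[
\psi(a,b)=\Big(\frac{r+a}{1+ra},\frac{\sqrt\sigma\,b}{1+ra}\Big)
\]
is an automorphism of the Euclidean ball, with $\psi(0)=y$ and $\psi'(0)=\operatorname{diag}(\sigma,\sqrt\sigma)$. The Schwarz lemma for $f\circ\psi$ shows that the row-valued map
\[
u(f)=\begin{bmatrix}\sigma\,\partial_af(y)&\sqrt\sigma\,\partial_bf(y)\end{bmatrix}
\]
is contractive on $Z_y$.

Let $g=1-a-\kappa b^2$. Since $\re g\ge0$ on $K$ and $g(y)=\epsilon$, the functions
\[
f_1=\frac{\epsilon-g}{\epsilon+g},\qquad f_2=\frac{2\epsilon b}{\epsilon+g}
\]
belong to $Z_y$. On $K$ we have $|\epsilon+g|^2-|\epsilon-g|^2=4\epsilon\re g\ge4\epsilon^2|b|^2$. Therefore the row $[f_1\ \ f_2]$ has norm at most one. On the other hand,
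\[
u(f_1)=\begin{bmatrix}1-\epsilon/2&0\end{bmatrix},\qquad u(f_2)=\begin{bmatrix}0&\sqrt\sigma\end{bmatrix}.
\]
The squared norm of the row $[u(f_1)\ \ u(f_2)]$ is thus
\[
(1-\epsilon/2)^2+\epsilon(2-\epsilon)=1+\epsilon-\tfrac34\epsilon^2>1.
\]
So $u$ is not completely contractive, and Lemma \ref{parrott} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dilation}]
(i) Fix an interior point $y$ of $K$. The map
\[
q:Z_y\to\C^3,\qquad q(f)=(\partial_1f(y),\partial_2f(y),\partial_3f(y))
\]
is surjective, and it is bounded by Cauchy's estimates. Lemma \ref{three} gives $N_1,N_2,N_3\in M_3$ such that $u(f)=\sum_{i\le3}\partial_if(y)N_i$ is contractive but not completely contractive on $Z_y$. Apply Lemma \ref{parrott}, with $N_i=0$ for $i>3$.

\smallskip
(ii) The bidisc has the dilation property by And\^o's theorem. Conversely, suppose that the unit ball $K$ of $X$ has it. The first step is Paulsen's argument \cite{Pa92}. If $v:X^*\to M_n$ is a contraction, then $u(f)=v(f'(0))$ is contractive on $Z_0$ by the Schwarz lemma. By Lemma \ref{parrott} it is completely contractive. The linear functions in $Z_0$ form a copy of $\MIN(X^*)$, on which $u$ equals $v$. Hence $X^*$, and therefore $X$, has a unique operator space structure. By Theorem \ref{main}, we may assume that $X=X_\theta$, and we must exclude $\theta>0$.

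Let $\theta>0$. In the coordinates given by $z=(a+ib)/2$ and $w=(a-ib)/2$, we have $z+e^{2it}w=e^{it}(a\cos t+b\sin t)$. Thus
\[
K=\{(a,b):|a\cos t+b\sin t|\le1\text{ for all }|t|\le\theta/2\},
\]
and $K$ contains the Euclidean unit ball. Choose $\lambda\in(0,1)$ so small that $\arctan(\lambda|b|)\le\theta/2$ on $K$. Given $(a,b)\in K$, put $\beta=\re b$ and $t=\arctan(\lambda\beta)$. Dividing $\re(a\cos t+b\sin t)\le1$ by $\cos t$, we get
\[
\re a+\lambda\beta^2\le\sqrt{1+\lambda^2\beta^2}\le1+\tfrac12\lambda\beta^2.
\]
Since $2\beta^2=|b|^2+\re(b^2)$, this says that
\[
\re\big(1-a-\tfrac\lambda4b^2\big)\ge\tfrac\lambda4|b|^2.
\]
Lemma \ref{boundary} now contradicts the dilation property. Therefore $\theta=0$.

\smallskip
(iii) Let $x$ be a point of $K$ farthest from the origin. Then $K$ lies in a closed Euclidean ball with $x$ on its boundary. As the boundary of $K$ is $C^2$, $K$ also contains such a ball. After a complex affine similarity, $x=(1,0)$, the inner ball is the unit ball, and the outer ball has centre $(1-R,0)$ and radius $R\ge1$. On the outer ball, $2R\re(1-a)\ge|b|^2$. So Lemma \ref{boundary} applies with $\kappa=0$ and $\epsilon=1/(2R)$.
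\end{proof}

\begin{rmrk}
For $\theta>0$, the unit ball of $X_\theta$ is a complete spectral set for every tuple with $T_iT_j=0$ for which it is a spectral set. Indeed, such a tuple is of the form in Lemma \ref{parrott} with $y=0$, possibly with operator blocks, and one applies Theorem \ref{family} to $X_\theta^*$, together with the matrix Schwarz lemma and automorphisms of the matrix ball. This is why the proof of (ii) has to leave the origin. We do not know a description of all compact subsets of $\C^2$ with the dilation property.
\end{rmrk}

\end{document}
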